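# Compatible products, rigid local systems, and the index conjecture for periodic contractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Killing-dual coproduct of a pencil of compatible Lie or associative products has a pole at every degenerate member. For every semisimple Lie or associative algebra, we classify the pencils for which these poles are simple. They correspond bijectively to certain rigid unitary local systems on the punctured sphere, with an ideal chosen at each puncture. We prove that the Lenard–Magri systems of all these pencils are Liouville integrable on every coadjoint orbit, and we compute the index of every member. This proves the Panyushev–Yakimova conjecture that each periodic contraction of a reductive Lie algebra has index equal to the rank. It also gives polynomial integrability of the normal geodesic flows on generalized symmetric spaces of compact semisimple groups.

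## 1. Introduction

We work over $\mathbb C$. Let $A$ be a semisimple Lie algebra or a semisimple associative algebra, of dimension $n$. In both cases we write its product as $xy$, left multiplication as $\ell_x$, and the trace form as $\kappa(x,y)=\operatorname{tr}\ell_x\ell_y$. Let $\mathfrak g$ be the underlying reductive Lie algebra.

A *pencil of type $A$* is a vector space $V$ with products $\mu_\lambda=\mu_0+\lambda\mu_1$, all Lie or all associative, such that $V_\infty=(V,\mu_1)\cong A$. A member $V_\lambda=(V,\mu_\lambda)$ is *singular* if its trace form $\kappa_\lambda$ is degenerate. All other members are isomorphic to $A$.

If $S_\lambda:V_\lambda\to A$ are isomorphisms, then $S_uS_v^{-1}/(u-v)$ solves the classical Yang–Baxter equation [OS3, §2]. Moreover, the Casimir functions of the nonsingular members generate a Poisson-commutative algebra $\mathcal Z\subset S(\mathfrak g)$, the *Lenard–Magri algebra*. The two basic problems are to classify pencils and to decide whether they give enough integrals.

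### Previous results

Odesskii and Sokolov [OS1, OS3] showed that pencils of type $\mathrm{Mat}_N$ are representations of "$M$-structures". They classified the $M$-structures whose two auxiliary algebras are semisimple, obtaining affine Dynkin diagrams.

For Lie algebras, Golubchik and Sokolov [GS] constructed families of examples. Panasyuk [Pa] analysed pencils adapted to a root decomposition, with classification lists that are partly conjectural. Abedin, Maximov and Stolin [AMS] partially classified Cartan-invariant non-unitary $r$-matrices.

Bolsinov's criterion [Bo] reduces completeness of $\mathcal Z$ to computing the indices of the singular members. (The *index* is the minimal dimension of a coadjoint stabilizer.) These indices were not known in general even for the pencil attached to one automorphism of finite order. That case is Conjecture 3.1 of Panyushev and Yakimova [PY]. It was known for orders 2 and 3, for inner automorphisms of $\mathfrak{sl}_N$, for $\mathfrak{so}_N$ and $G_2$, and in some further cases [PY, Y].

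### New results

Define the coproduct $\delta_\lambda:V\to V\otimes V$ as the adjoint of $\mu_\lambda$ with respect to $\kappa_\lambda$. It is rational in $\lambda$ and has a pole at every singular member (§2). We call the pencil **Fuchsian** if all these poles are simple.

For example, the pencils $x(a+\lambda)y$ on $\mathrm{Mat}_N$, with $a$ diagonalizable, are Fuchsian. So are their orthogonal and symplectic analogues and all the pencils of [PY].

Fix distinct $z_1,\dots,z_k\in\mathbb C$. Fix also standard loops around them, based at $\infty$, with product 1.

**Definition.** A *rigid datum* consists of:

- automorphisms $\theta_1,\dots,\theta_k$ of $A$ of finite order, with product 1, which generate a relatively compact group $\Gamma$;
- ideals $\mathfrak h_i\subset A^{\theta_i}$, with $\mathfrak h_i\ne A$.

Put $\mathfrak a=A^\Gamma$ and $\mathfrak c_i=A^{\theta_i}/\mathfrak h_i$. We require

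$$\sum_i\operatorname{codim}A^{\theta_i}=2\operatorname{codim}\mathfrak a, \tag{R}$$

$$\text{the natural map }\mathfrak a\to\bigoplus_i\mathfrak c_i\text{ is bijective.}\tag{T}$$

Write an automorphism of finite order as $\theta=\exp(2\pi iD_\theta)$, with the eigenvalues of $D_\theta$ in $[0,1)$. Call $\theta$ *balanced* if $\operatorname{tr}(D_\theta\operatorname{ad}y)=0$ for all $y\in\mathfrak g$. A datum is balanced if every $\theta_i$ is.

**Theorem A (classification).**

1. Given a rigid datum, let $V$ be the space of multivalued holomorphic $A$-valued functions on $\mathbb C\setminus\{z_i\}$ that have monodromy $\theta_i$, have a limit in $\mathfrak h_i$ at $z_i$, and are $O(\lambda)$ at infinity. The identity
$$fg=\mu_0(f,g)+\lambda\,\mu_1(f,g)$$
defines a Fuchsian pencil of type $A$ on $V$, with singular points $z_1,\dots,z_k$.
2. This gives a bijection from conjugacy classes of balanced rigid data to isomorphism classes of Fuchsian pencils of type $A$ with these singular points.
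3. For fixed $A$, only finitely many tuples $(\theta_i)$, up to conjugacy, occur in balanced rigid data.

Thus the only continuous parameters are the points $z_i$ and, in the Lie case, subspaces of the centres of the $A^{\theta_i}$. No symmetry of the pencil is assumed, and the $\theta_i$ may be outer.

For a reductive Lie algebra $\mathfrak r$, put $\nu(\mathfrak r)=\frac12(\dim\mathfrak r-\operatorname{rk}\mathfrak r)$. In the next theorem, associative products are replaced by their commutators.

**Theorem B (integrability).** For the pencil of any rigid datum, and hence for every Fuchsian pencil, the following hold.

1. $\operatorname{ind}V_{z_i}=\operatorname{rk}\mathfrak g+2\nu(\mathfrak c_i)$.
2. $\mathcal Z\subset S(\mathfrak g)^{\mathfrak a}$, and $\operatorname{trdeg}\mathcal Z=\frac12(n+\operatorname{rk}\mathfrak g)-\nu(\mathfrak a)$.
3. There is a subalgebra $\mathcal Z'\subset S(\mathfrak a)$, equal to $\mathbb C$ when $\mathfrak a$ is abelian, such that $\mathcal Z\mathcal Z'$ is Poisson-commutative and complete on **every** coadjoint orbit $\mathbb O\subset\mathfrak g^*$. In fact, all its nonempty level sets on $\mathbb O$ have dimension $\frac12\dim\mathbb O$.

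In particular, the matrix tops of [OS2], whose Hamiltonians lie in $\mathcal Z$, are Liouville integrable on every orbit whenever the pencil is Fuchsian.

Let $\mathfrak g=\bigoplus_{j=0}^{m-1}\mathfrak g_j$ be a $\mathbb Z/m$-grading. Its *periodic contraction* $\mathfrak g_{(0)}$ keeps the bracket $[\mathfrak g_i,\mathfrak g_j]$ when $i+j<m$ and sets it to zero otherwise.

**Corollary C (the Panyushev–Yakimova conjecture).** For every periodic grading of a reductive Lie algebra, $\operatorname{ind}\mathfrak g_{(0)}=\operatorname{rk}\mathfrak g$.

**Corollary D.** Let $G$ be a compact connected semisimple group, $\theta$ an automorphism of finite order, and $(G^\theta)^0\subset H\subset G^\theta$. The geodesic flow of every normal metric on $G/H$ is Liouville integrable by real-analytic integrals polynomial in the momenta.

Known cases of Corollary D include symmetric spaces, flag manifolds [MP] and Ledger–Obata spaces [Jo]. For general compact homogeneous spaces, noncommutative integrability was known [BJ].

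**Scope.** We do not classify pencils with higher-order poles. Some restriction is to be expected. Any splitting of $A$ into two subalgebras gives a pencil, and every unital algebra $B$ gives a splitting $\operatorname{End}B=B\oplus\{x:x(1)=0\}$.

**Sources of ideas.** Describing $r$-matrices by sheaves of algebras without cohomology goes back to Cherednik; see [Ab]. Orders in loop algebras were used by Stolin [St]. We treat parahoric structures through ramified covers, as in [BS]. The balanced condition is a local form of Panasyuk's "principal" normalization [Pa]. Proposition 6 adapts Ginzburg's proof that the global nilpotent cone is isotropic [Gi]. A parahoric version of that theorem, for split groups in genus greater than one, is in [BKV].

## 2. Local theory

We use the following theorem of Borel and Tits [BT].

> **(BT)** Let $\mathfrak n\neq0$ be a subalgebra of a reductive Lie algebra, consisting of nilpotent elements. Then $\mathfrak n$ lies in the nilradical of a parabolic subalgebra that is stable under every automorphism preserving $\mathfrak n$. In particular, this proper parabolic contains the normalizer of $\mathfrak n$.

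Put $O=\mathbb C[[t]]$ and $K=\mathbb C((t))$. An *order* is a multiplicatively closed $O$-lattice in a $K$-form of $A$; no unit is required. For a lattice $L$ put
$$L^\perp=\{y:\kappa(y,L)\subset tO\}.$$
Then $L^{\perp\perp}=L$, and $L^\vee=t^{-1}L^\perp$ is the dual lattice.

At a point $z\in\mathbb C$, a pencil gives the order $L=V[[t]]$, where $t=\lambda-z$. Suppose $\delta_\lambda$ is regular at $z$. Then $L^\vee$ is an order, so $\kappa$ is integral on it. Hence $L^\vee=L$ and $z$ is nonsingular.

The pole of $\delta_\lambda$ is at most simple exactly when $\kappa(L,L^\perp L^\perp)\subset tO$. We call such orders Fuchsian. Since $\kappa(x,yz)$ is cyclically symmetric, this condition is equivalent to each of
$$L^\perp L^\perp\subset L^\perp,\qquad LL^\perp\subset L,\qquad L^\perp L\subset L.\tag{1}$$

For $\theta$ of finite order and $w\in\mathbb Q$, let $A_w$ be its $e^{2\pi iw}$-eigenspace. Let $A(\theta)$ be the $K$-algebra of series $\sum_{w\gg-\infty}y_wt^w$ with $y_w\in A_w$. Let $P(\theta)$ and $P^+(\theta)$ consist of the series with $w\ge0$ and with $w>0$. Then
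$$P(\theta)^\perp=P^+(\theta),\qquad P(\theta)/P^+(\theta)=A^\theta .$$

Suppose $\zeta\in A^\theta$ and $\operatorname{ad}\zeta$ is diagonalizable with rational eigenvalues. Then there is a *regrading* isomorphism
$$t^{\operatorname{ad}\zeta}:A(\theta)\to A(\theta e^{2\pi i\operatorname{ad}\zeta}).$$

**Lemma 1.** Every order $M$ lies in some $P(\theta)$, under a suitable identification $M\otimes K\cong A(\theta)$.

*Proof.* This is a standard consequence of Bruhat–Tits theory [Ti]. The automorphisms $\exp\operatorname{ad}y$, for $y\in M$, converge coefficientwise and preserve $M$. They therefore generate a bounded subgroup of the adjoint group. This subgroup fixes the barycentre of a facet of the building.

Over a suitable extension $\mathbb C((s))$, with $s^m=t$, the group splits and the barycentre becomes hyperspecial. It then defines a Galois-stable order isomorphic to $A[[s]]$. The Galois action on this order can be made constant, since a finite group has trivial $H^1$ with values in a pro-unipotent group. Its invariants are therefore some $P(\theta)$.

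For $y\in M$, the derivation $\operatorname{ad}y$ preserves $A[[s]]$, so $y\in A[[s]]$ modulo the centre. In the associative case $y$ is integral over $O$, so its central component is integral too. ∎

**Lemma 2.** An order is Fuchsian if and only if it is isomorphic to
$$L(\theta,\mathfrak h)=\mathfrak h+P^+(\theta)$$
for some $\theta$ and some ideal $\mathfrak h\subset A^\theta$. The lattice $P(\theta)$ is determined by the order.

*Proof.* We have $L(\theta,\mathfrak h)^\perp=L(\theta,\mathfrak h^\perp)$, where $\mathfrak h^\perp$ is taken in $A^\theta$ and is an ideal. So (1) holds.

Conversely, let $L$ be Fuchsian. By (1), $M=L+L^\perp$ is an order containing $L$ as an ideal. Choose $P=P(\theta)\supset M$ with $\dim P/M$ minimal. Then $P^+\subset M^\perp=L\cap L^\perp$. Inside $\mathfrak m=A^\theta$ put
$$\mathfrak q=M/P^+,\qquad \mathfrak h=L/P^+,\qquad \mathfrak r=M^\perp/P^+=\mathfrak q^\perp\subset\mathfrak q .$$

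The subalgebra $\mathfrak q$ lies in no proper parabolic $\mathfrak p$ of $\mathfrak m$. Otherwise, regrading by a small rational multiple of a grading element of $\mathfrak p$ would identify $\mathfrak p+P^+$ with some $P(\theta')$, contradicting minimality.

The form $\kappa$ vanishes on the ideal $\mathfrak r$ of $\mathfrak q$, so $\mathfrak r$ is solvable by Cartan's criterion. Hence $[\mathfrak q,\mathfrak r]$ consists of nilpotent elements, and (BT) forces $[\mathfrak q,\mathfrak r]=0$. The centralizer of a noncentral element of $\mathfrak m$ lies in a proper parabolic, so $\mathfrak r$ is central in $\mathfrak m$. Therefore $\mathfrak q=\mathfrak r^\perp\supset[\mathfrak m,\mathfrak m]$.

In the Lie case, it follows that the ideal $\mathfrak h$ of $\mathfrak q$ is an ideal of $\mathfrak m$. In the associative case, $\mathfrak r$ is a subalgebra of the centre of the semisimple algebra $\mathfrak m$, so it is spanned by idempotents. Since $\kappa(e,e)>0$ for a nonzero idempotent $e$, we get $\mathfrak r=0$ and $\mathfrak q=\mathfrak m$. Again $\mathfrak h$ is an ideal of $\mathfrak m$.

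Finally, for any ideal $\mathfrak h$, the ideal $\mathfrak h\cap\mathfrak h^\perp$ is solvable. It is thus central in $A^\theta$ and consists of semisimple elements. So $P^+$ is the set of $y\in L\cap L^\perp$ for which $\ell_y$ is topologically nilpotent, and $P=(P^+)^\perp$. ∎

**Lemma 3.**

1. Every $P(\theta)$ is isomorphic to some $P(\theta')$ with $\theta'$ balanced.
2. If $\theta$ and $\theta'$ are balanced, of orders dividing $m$, then every isomorphism $P(\theta)\to P(\theta')$ extends to an automorphism of $A[[t^{1/m}]]$.

*Proof.* (1) The centre of $\mathfrak g$ is unaffected by regrading and does not contribute to the traces. So we may work in $[\mathfrak g,\mathfrak g]$, with Killing form $B$.

A $\theta$-stable compact form gives an adjoint operation $x\mapsto x^*$ and a Hermitian product $B(x,y^*)$. Choose an orthonormal basis $e_a$ of eigenvectors of $D=D_\theta$, with eigenvalues $w_a$. The Casimir identity reads $\sum_a\operatorname{ad}e_a^*\operatorname{ad}e_a=1$. Put
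$$\zeta=\sum_aw_a[e_a^*,e_a],\qquad W=D+\operatorname{ad}\zeta .$$
Then $B(\zeta,y)=-\operatorname{tr}(D\operatorname{ad}y)$, so $\operatorname{tr}(W\operatorname{ad}y)=0$ for all $y$.

The functional $y\mapsto\operatorname{tr}(D\operatorname{ad}y)$ is a character of the fixed subalgebra and is rational on its cocharacters. Hence $\zeta$ is central in that subalgebra, and $\operatorname{ad}\zeta$ is diagonalizable with rational eigenvalues.

Let $Dx=wx$. We claim that
$$Wx=\sum_{a:\ w_a+w\ge1}[e_a^*,[e_a,x]].\tag{2}$$
The right side equals $\sum_a[e_a^*,(w_a+w-D)[e_a,x]]$. Invariance of $\sum e_a^*\otimes e_a$ gives
$$\sum_a[e_a^*,D[e_a,x]]=\sum_aw_a[e_a,[e_a^*,x]].$$
So the right side of (2) is $wx+[\zeta,x]$, as claimed.

Now let $x$ be a unit eigenvector of both $D$ and $W$, with eigenvalues $w$ and $w'$. By (2) and the Casimir identity,
$$w'=\sum_{w_a+w\ge1}|[e_a,x]|^2,\qquad 1-w'=\sum_{w_a+w<1}|[e_a,x]|^2 .$$
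If $[\zeta,x]=0$, then $w'=w$. Otherwise $w\ne0$ and $x$ is nilpotent, so $[x^*,x]\neq0$. Since $x^*\in A_{1-w}$, this gives $w'>0$. Since $\zeta\in A_0$ and $[\zeta,x]\ne0$, we also have $w'<1$.

Thus $W=D_{\theta'}$ for $\theta'=\theta e^{2\pi i\operatorname{ad}\zeta}$, and $\theta'$ is balanced. Regrading sends the basis $xt^w$ of $P(\theta)$ to the basis $xt^{w'}$ of $P(\theta')$.

(2) The derivation $\partial=t\,d/dt$ acts on $P/tP$ as $D_\theta$, and $P^+$ strictly raises the filtration by exponents. So being balanced means that
$$\operatorname{tr}(\partial\circ\operatorname{ad}y\mid P/tP)=0\quad\text{for all }y\in P.$$

Let $F$ be an isomorphism. The difference $\partial-F^{-1}\partial F$ is a $K$-linear derivation, so it equals $\operatorname{ad}u$ with $u$ in the derived algebra. Subtracting the two trace identities gives $B(u,y)\in tO$ for all $y\in P$. Hence $u\in P^+$.

In the variable $s=t^{1/m}$, the matrix of $F$ satisfies
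$$dF/ds=-mF\operatorname{ad}(u/s).$$
This linear equation has regular coefficients, so $F$ is regular and invertible at $s=0$. ∎

## 3. Proof of Theorem A

### From a datum to a pencil

Take the flat bundle of algebras on $\mathbb P^1\setminus\{z_i\}$ with monodromy $\theta_i$. Extend it to vector bundles $\mathcal L\subset\mathcal P$ on $\mathbb P^1$, using the lattices $L(\theta_i,\mathfrak h_i)\subset P(\theta_i)$.

The group $\Gamma$ preserves a Hermitian norm. The squared norm of a global section of $\mathcal P$ is bounded and subharmonic, hence constant. So the section is horizontal, and $H^0(\mathcal P)=\mathfrak a$.

The residue formula for the degree, together with $\dim A_w=\dim A_{-w}$, gives
$$\deg\mathcal P=-\sum_i\operatorname{tr}D_{\theta_i}=-\tfrac12\sum_i\operatorname{codim}A^{\theta_i}.$$
By Riemann–Roch, (R) is equivalent to $H^1(\mathcal P)=0$. The exact sequence $0\to\mathcal L\to\mathcal P\to\bigoplus\mathfrak c_i\to0$ now shows that
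$$\text{(R) and (T)}\iff H^0(\mathcal L)=H^1(\mathcal L)=0.\tag{3}$$

By Grothendieck's splitting theorem, $\mathcal L=V\otimes\mathcal O(-\infty)$, where $V=H^0(\mathcal L(\infty))$ is the space in the theorem. The product of two elements of $V$ lies in $H^0(\mathcal L(2\infty))=V\oplus\lambda V$. This defines $\mu_0$ and $\mu_1$.

The maps $S_\lambda f=f(\lambda)$ and $S_\infty f=\lim f(\lambda)/\lambda$ are algebra isomorphisms onto $A$ away from the $z_i$. The order at $z_i$ is $L(\theta_i,\mathfrak h_i)$. It is Fuchsian, and it is not self-dual because $\mathfrak h_i\ne A$. This proves part 1.

### From a pencil to an equivariant bundle

Given a Fuchsian pencil, put $\mathcal L=V\otimes\mathcal O(-\infty)$, with pointwise product $\mu_\lambda$. Lemmas 2 and 3 give a canonical bundle $\mathcal P\supset\mathcal L$ with local models $P(\theta_i)\supset L(\theta_i,\mathfrak h_i)$, where each $\theta_i$ is balanced. So far the $\theta_i$ are only local data.

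Put $\mathfrak a=H^0(\mathcal P)$. Since $\mathcal L$ has no cohomology, $\mathfrak a\to\bigoplus\mathfrak c_i$ is bijective.

Choose an auxiliary point $z_0\in\mathbb C$ and a common multiple $m$ of the orders of the $\theta_i$. Let $\pi:C\to\mathbb P^1$ be the Galois cover, with group $\Delta$, obtained by adjoining $m$-th roots of all $(\lambda-z_i)/(\lambda-z_0)$.

Modify $\pi^*\mathcal P$ over each $z_i$ to the lattice $A[[t^{1/m}]]$. This gives a $\Delta$-equivariant bundle of algebras $E$ on $C$, with every fibre isomorphic to $A$. It is canonical by Lemma 3(2). It has degree zero because $\kappa$ is nondegenerate on it.

For an equivariant subquotient bundle $F$ of $E$, put $\bar F=(\pi_*F)^\Delta$. This functor is exact, $\bar E=\mathcal P$, and
$$\frac{\deg F}{|\Delta|}=\deg\bar F+\sum_i\operatorname{tr}(D_{\theta_i}\mid F).\tag{4}$$
Each trace is taken on a fibre over $z_i$.

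### The bundle $E$ is polystable

Let $\mathfrak q\subset E$ be a $\Delta$-stable bundle of parabolic subalgebras, with nilradical $\mathfrak u$. For $j\ge1$ put
$$F^1=\mathfrak u,\qquad F^{j+1}=[\mathfrak u,F^j],\qquad F^{1-j}=(F^j)^\perp .$$
In each fibre there is a grading element $\zeta\in[\mathfrak g,\mathfrak g]$ such that $F^j$ is the sum of the eigenspaces of $\operatorname{ad}\zeta$ with eigenvalues at least $j$. These elements form an affine space $\zeta+\mathfrak u$. So over $z_i$ we may choose one, $\zeta_i$, fixed by $\theta_i$.

**Lemma 4.** If $\mathfrak a\subset H^0(\bar{\mathfrak q})$, then $\sum_{j\ge1}\deg F^j\le0$. Equality implies $H^1(\bar{\mathfrak u})=0$.

*Proof.* Over $z_i$ we have
$$\sum_{j\ge1}\Big(\operatorname{tr}(D_{\theta_i}\mid F^j)-\operatorname{tr}(D_{\theta_i}\mid E/F^{1-j})\Big)=\operatorname{tr}(D_{\theta_i}\operatorname{ad}\zeta_i)=0,$$
because $\theta_i$ is balanced. The bundles $F^j$ and $E/F^{1-j}$ are dual. Hence (4) gives
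$$\frac2{|\Delta|}\sum_{j\ge1}\deg F^j=\sum_{j\ge1}\Big(\chi(\bar F^j)-\chi(\mathcal P/\bar F^{1-j})\Big).\tag{5}$$

Since $\mathfrak a$ surjects onto $\mathcal P/\mathcal L$, we have $\mathcal L+\bar{\mathfrak q}=\mathcal P$. So $\mathcal P/\bar F^{1-j}$ is a quotient of $\mathcal L$, and its $H^1$ vanishes.

Also, $\mathfrak q^{\theta_i}$ surjects onto $\mathfrak c_i$. The image of $\mathfrak u^{\theta_i}$ is therefore a nilpotent ideal of the reductive algebra $\mathfrak c_i$, hence central. Since $\mathfrak u^{\theta_i}=[\zeta_i,\mathfrak u^{\theta_i}]$, this image is zero. Thus $\bar F^j\subset\bar{\mathfrak u}\subset\mathcal L$, and $H^0(\bar F^j)=0$.

Every term on the right of (5) is therefore nonpositive. Equality forces $H^1(\bar{\mathfrak u})=0$. ∎

*Semistability.* Suppose $E$ is unstable. The step of its Harder–Narasimhan filtration with slopes $\ge0$ is a parabolic subbundle $\mathfrak q$, whose nilradical $\mathfrak u\ne0$ is the step with slopes $>0$ [AB, §10]. It is $\Delta$-stable and contains all global sections.

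Each nonzero $F^j$ with $j\ge1$ is a quotient of $\mathfrak u^{\otimes j}$, all of whose slopes are positive. So $\deg F^j>0$, contradicting Lemma 4.

*Polystability.* The equivariant semistable bundles of degree zero on $C$ form a neutral Tannakian category. Use the fibre at a point over $\infty$, and let $\Theta\subset\operatorname{Aut}A$ be the Tannaka group of $E$. Then $A^\Theta=\mathfrak a$.

Let $\operatorname{ad}\mathfrak n$, with $\mathfrak n\subset[\mathfrak g,\mathfrak g]$, be the Lie algebra of the unipotent radical of $\Theta$. We have $[\mathfrak n,\mathfrak a]=0$.

Suppose $\mathfrak n\ne0$. By (BT) there is a $\Theta$-stable parabolic $\mathfrak q\supset\mathfrak a$ with $\mathfrak n\subset\mathfrak u$. It defines a parabolic subbundle for which all $F^j$ have degree zero. By Lemma 4, $H^1(\bar{\mathfrak u})=0$.

The class of $\zeta$ in $\mathfrak q/\mathfrak u$ is fixed by $\Theta$, so it is a global section of $\bar{\mathfrak q}/\bar{\mathfrak u}$. It lifts to an element $y\in\mathfrak a\cap(\zeta+\mathfrak u)$. Then $\operatorname{ad}y$ is invertible on $\mathfrak u$ but kills $\mathfrak n$, a contradiction.

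So $\Theta$ is reductive. The sum of the stable degree-zero subbundles of $E$ is $\Delta$-stable, and therefore has a complement in the category. This complement has no stable degree-zero subbundle, so it vanishes. Thus $E$ is polystable.

### Recovering the datum

By Narasimhan–Seshadri [NS], polystable bundles of degree zero on $C$ are equivalent, as a tensor category, to unitarizable local systems. So $E$ has a canonical flat connection. This connection is $\Delta$-invariant, and the product is horizontal.

The connection descends to $\mathbb P^1\setminus\{z_1,\dots,z_k\}$. There is no monodromy at $z_0$, because inertia acts trivially on the fibres there. The monodromy group is relatively compact, since a subgroup of finite index is.

In a horizontal frame over $z_i$, inertia acts by a constant automorphism. So the local monodromy is conjugate to $\theta_i$, and $\mathcal L\subset\mathcal P$ are the extensions constructed in part 1. By (3), we have obtained a balanced rigid datum that defines our pencil.

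Conversely, for a pencil built from a balanced datum, $E$ is the pullback of the original flat bundle, extended over the ramification points. An isomorphism of two such pencils extends to an equivariant isomorphism of the bundles $E$, by Lemmas 2 and 3(2). It is horizontal by unitarity, so it conjugates the data. This proves part 2.

### Finiteness

We have $k\le2n$, because $\det\kappa_\lambda$ has degree $2n$.

Every automorphism of finite order is conjugate to some $\sigma e^{2\pi i\operatorname{ad}x}$. Here $\sigma$ runs over a finite list, and $x$ lies in a bounded part of a rational Cartan subspace fixed by $\sigma$ [Kac, Ch. 8]. Regrading shows that there are finitely many isomorphism types of $P(\theta)$. By Lemma 3(2), there are finitely many balanced conjugacy classes.

Inside a maximal compact subgroup of $\operatorname{Aut}A$, the tuples with prescribed classes and product 1 form a real algebraic set. Condition (R) says that the parabolic $H^1$ of the local system vanishes. By Weil's criterion [We], the orbit of such a tuple is open. It is also closed, and a real algebraic set has finitely many components. This proves part 3. ∎

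## 4. Proof of Theorem B

Fix a rigid datum, not necessarily balanced. Let $E$ be the pullback of its flat bundle to a cover $C$ as above, extended over the ramification points. Identify $V$ with $\mathfrak g$ by $S_\infty$, and $\mathfrak g^*$ with $\mathfrak g$ by $\kappa$.

### The Lax matrix

For $\xi\in V^*$ define $\varphi_\xi(\lambda)$ by
$$\kappa(\varphi_\xi(\lambda),f(\lambda))=\xi(f)\qquad(f\in V).$$
The Casimirs of $V_\lambda$ are the functions $\xi\mapsto I(\varphi_\xi(\lambda))$, where $I$ is an invariant polynomial on $\mathfrak g$. So the common zero set of the positive-degree part of $\mathcal Z$ is
$$\mathcal N=\{\xi:\ \varphi_\xi(\lambda)\text{ is nilpotent for all }\lambda\}.$$

An element $y\in\mathfrak a$ acts on $V$ by $f\mapsto[y,f]$, and every $S_\lambda$ carries this action to $\operatorname{ad}y$. Hence $\mathcal Z\subset S(\mathfrak g)^{\mathfrak a}$.

At infinity, $\varphi_\xi=\xi/\lambda+O(\lambda^{-2})$. At $z_i$ we have $\varphi_\xi\in L(\theta_i,\mathfrak h_i)^\vee$, so
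$$(\lambda-z_i)\varphi_\xi\in\eta_i+P^+(\theta_i)\quad\text{for some }\eta_i\in\mathfrak h_i^\perp=\mathfrak c_i^* .$$
Apply the residue theorem to $\kappa(\varphi_\xi,y)\,d\lambda$ for $y\in\mathfrak a$. Under the identification (T), it gives
$$\xi|_{\mathfrak a}=(\eta_1,\dots,\eta_k).\tag{6}$$
If $\xi\in\mathcal N$, then $\xi$ and all the $\eta_i$ are nilpotent, being limits of nilpotent elements.

### The null cone is isotropic

On a nilpotent orbit of a reductive Lie algebra, define a one-form by $\alpha_e([y,e])=\kappa(e,y)$. It is well defined because $e$ is orthogonal to its centralizer. Its differential is, up to sign, the Kirillov symplectic form.

**Lemma 5.** Let $e(\tau)$ be a holomorphic curve in one nilpotent orbit of a reductive algebra $\mathfrak r$. Let $\mathfrak q(\tau)$ be a holomorphic curve of parabolics with $e(\tau)\in\mathfrak q(\tau)^\perp$. Then $\alpha(\dot e)=\kappa(e,\dot{\mathfrak q})$, where $\dot{\mathfrak q}\in\mathfrak r/\mathfrak q$ is the velocity.

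*Proof.* Conjugating by a curve in the group changes both sides by the same amount. So we may assume that $e$ is constant.

The Jacobson–Morozov parabolic subgroup $Q$ of $e$ satisfies $\kappa(e,\operatorname{Lie}Q)=0$ and has finitely many orbits on the flag variety. Outside a discrete set of $\tau$, the curve $\mathfrak q(\tau)$ stays in one $Q$-orbit. There $\dot{\mathfrak q}$ comes from $\operatorname{Lie}Q$, so $\kappa(e,\dot{\mathfrak q})=0$. The identity extends by continuity. ∎

**Proposition 6.** Let $\mathbb O\subset\mathfrak g^*$ and $\mathbb O'\subset\mathfrak a^*$ be nilpotent orbits. Let $Y\subset\mathcal N\cap\mathbb O$ be a smooth irreducible subvariety that the restriction map $p:\xi\mapsto\xi|_{\mathfrak a}$ sends into $\mathbb O'$. Then
$$\alpha_{\mathbb O}|_Y=p^*\alpha_{\mathbb O'} .$$

*Proof.* Over the function field of $Y\times C$, the Lax matrix $\varphi$ is a nilpotent element. Its Jacobson–Morozov parabolic $\mathfrak q$ is canonical. So it is defined over this field and is $\Delta$-invariant, and $\varphi\in\mathfrak q^\perp$.

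As a rational section of a Grassmann bundle, $\mathfrak q$ is regular outside a set of codimension at least two. That set does not dominate $Y$. After shrinking $Y$, which is harmless, we obtain a parabolic subbundle on all of $Y\times C$.

Differentiating along a curve $\xi(\tau)$ in $Y$ gives $\dot{\mathfrak q}\in H^0(C,E/\mathfrak q)^\Delta$. Therefore
$$\omega=\kappa(\varphi_\xi,\dot{\mathfrak q})\,d\lambda$$
is a well-defined rational one-form on $\mathbb P^1$. It has at most simple poles at the $z_i$ and $\infty$, and no other poles.

Its residue at $\infty$ is $-\kappa(\xi,\dot{\mathfrak q}(\infty))$. By Lemma 5, this is $-\alpha(\dot\xi)$.

Over $z_i$, the fibre $\mathfrak q_i$ is $\theta_i$-stable for every $\tau$. So $\mathfrak q_i^{\theta_i}$ is a curve of parabolics of $\mathfrak g^{\theta_i}$, orthogonal to $\eta_i$. Its velocity is
$$\dot{\mathfrak q}_i\in(\mathfrak g/\mathfrak q_i)^{\theta_i}=\mathfrak g^{\theta_i}/\mathfrak q_i^{\theta_i}.$$
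By (6), $\eta_i$ stays in one orbit. Lemma 5, applied to $\mathfrak g^{\theta_i}$, gives $\operatorname{Res}_{z_i}\omega=\alpha(\dot\eta_i)$.

The residues sum to zero, and by (6) this is the assertion. ∎

Thus $\xi\mapsto(\xi,\xi|_{\mathfrak a})$ embeds $Y$ isotropically in $\mathbb O\times\mathbb O'$, with the sign of the second symplectic form reversed. There are finitely many nilpotent orbits, so $\dim\mathcal N\le\nu(\mathfrak g)+\nu(\mathfrak a)$.

The algebra $\mathcal Z$ is generated in bounded degree, hence finitely generated. The fibre dimension theorem gives
$$\operatorname{trdeg}\mathcal Z\ \ge\ n-\dim\mathcal N\ \ge\ \tfrac12(n+r)-\nu(\mathfrak a),\qquad r=\operatorname{rk}\mathfrak g.\tag{7}$$

### Parts 1 and 2

Take a generic $\xi$ and consider the pencil of skew forms $\omega_\lambda=\xi([\cdot,\cdot]_\lambda)$. Its generic corank is $r$. Its corank at $z_i$ is $r+d_i$, where $d_i=\operatorname{ind}V_{z_i}-r$.

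Let $\Lambda$ be the span of the kernels of the forms of corank $r$. It contains $d_\xi\mathcal Z$. For the finitely many remaining nonsingular values of $\lambda$, this follows by continuity.

The Jordan–Kronecker normal form [Th] splits the pencil into $r$ Kronecker blocks and a generically nondegenerate part, of dimension $J\ge\sum d_i$. It gives $\dim\Lambda=\frac12(n+r-J)$. Hence
$$\operatorname{trdeg}\mathcal Z\le\tfrac12(n+r)-\tfrac12\sum_id_i.\tag{8}$$

Next we show that $d_i\ge2\nu(\mathfrak c_i)$. Regard $\mathfrak c_i$ as an ideal of $\mathfrak a$, using (T). For $y\in\mathfrak c_i$, the function $(\lambda-z_i)y$ belongs to $V$, and $S_\infty$ sends it to $y$. So on $V=\mathfrak g$ we have
$$[y,f]_\lambda=(\lambda-z_i)[y,f].$$

Choose $U\subset\mathfrak c_i$ of dimension $2\nu(\mathfrak c_i)$ on which $\omega_\infty$ is nondegenerate, and let $U'$ be its $\omega_\infty$-orthogonal complement. The decomposition $V=U\oplus U'$ is orthogonal for every $\omega_\lambda$. On $U'$ the corank is generically $r$, hence at least $r$ at $z_i$. On $U$ the form $\omega_{z_i}$ vanishes. So $d_i\ge2\nu(\mathfrak c_i)$.

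By (T), $\nu(\mathfrak a)=\sum\nu(\mathfrak c_i)$. Comparing (7) with (8) forces equality everywhere. This proves parts 1 and 2.

### Part 3

For any automorphism $\theta\ne1$ of finite order of a semisimple Lie algebra $\mathfrak s$, the data
$$(\theta_1,\theta_2)=(\theta,\theta^{-1}),\qquad(\mathfrak h_1,\mathfrak h_2)=(\mathfrak s^\theta,0)\tag{9}$$
satisfy (R) and (T).

If $\mathfrak a$ is abelian, put $\mathcal Z'=\mathbb C$. Otherwise apply (9) to $\mathfrak s=[\mathfrak a,\mathfrak a]$, with an inner $\theta$ whose fixed algebra is a Cartan subalgebra. Let $\mathcal Z'$ be the resulting Lenard–Magri algebra. Since this fixed algebra is abelian, Proposition 6 shows that $\alpha$ vanishes on the null cone of $\mathcal Z'$ in each nilpotent orbit.

The algebra $\mathcal Z\mathcal Z'$ is Poisson-commutative because $\mathcal Z\subset S(\mathfrak g)^{\mathfrak a}$. Let $\tilde{\mathcal N}$ be its null cone. By Proposition 6 again, $\tilde{\mathcal N}$ meets each nilpotent orbit of $\mathfrak g$ in an isotropic subvariety.

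Let $\mathbb O$ be any orbit and $X\subset\mathbb O$ a nonempty level set. The asymptotic cone of $X$ has dimension $\dim X$. It lies in $\tilde{\mathcal N}$, since $\mathcal Z\mathcal Z'$ has homogeneous generators. It also lies in the asymptotic cone of $\mathbb O$, which is a finite union of nilpotent orbits of dimension at most $\dim\mathbb O$.

Therefore $\dim X\le\frac12\dim\mathbb O$. Poisson-commutativity gives the reverse inequality. ∎

## 5. Consequences

**Proof of Corollary C.** The centre splits off, so we may assume that $\mathfrak g$ is semisimple. Let $\theta$ define the grading; the case $\theta=1$ is trivial. For the datum (9),
$$V_{z_1}=P(\theta)/tP(\theta)=\mathfrak g_{(0)},\qquad\mathfrak c_1=0 .$$
Apply Theorem B(1). ∎

**Proof of Corollary D.** Let $\theta\ne1$ have order $m$. Use (9) for the complexified Lie algebra, and put $\mathfrak p=\bigoplus_{0<j<m}\mathfrak g_j$. For $\xi\in\mathfrak p$,
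$$\varphi_\xi=\frac1{\lambda-z_1}\sum_js^j\xi_j,\qquad s^m=\frac{\lambda-z_1}{\lambda-z_2}.$$
Indeed, the pairing of this expression with any $f\in V$ is holomorphic on $\mathbb P^1$ and equals $\xi(f)$ at infinity.

So $\mathcal Z|_{\mathfrak p}$ is generated by the coefficients of the polynomials $I(\sum s^j\xi_j)$. These are $H$-invariant. The algebra is stable under complex conjugation, which exchanges $j$ and $m-j$. Its real elements therefore give commuting $G$-invariant functions on $T^*(G/H)=G\times_H\mathfrak p_{\mathbb R}$.

Since $\mathcal Z'$ is constant on $\mathfrak p$, Theorem B(3) shows that the level sets of $\mathcal Z$ in $\mathbb O\cap\mathfrak p$ have dimension at most $\frac12\dim\mathbb O$.

Choose an adjoint orbit of maximal dimension $d$ among those meeting $\mathfrak p_{\mathbb R}$. A suitable real Mishchenko–Fomenko argument-shift algebra is complete on this orbit [Bo, BJ]. Add its pullback under the moment map $[g,\xi]\mapsto\operatorname{Ad}_g\xi$. All these functions commute with each other and with the Hamiltonian of any normal metric.

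Work near a point where the shift algebra has rank $d/2$ along the orbit. A common level set fixes the compact orbit. It also confines each of $\xi$ and $\operatorname{Ad}_g\xi$ to a set of real dimension at most $d/2$. Its dimension is thus at most
$$\tfrac d2+\tfrac d2+(\dim G-d)-\dim H=\dim G/H .$$
So there are $\dim G/H$ independent integrals at some point. By analyticity they are independent almost everywhere. ∎

### The matrix algebra

For $A=\mathrm{Mat}_N$, Theorem A takes a concrete form. Write $\theta_i=\operatorname{Ad}g_i$, with $g_i\in U(N)$ and $g_1\cdots g_k=1$. Decompose $\mathbb C^N=\bigoplus_j\rho_j\otimes\mathbb C^{n_j}$, with the $\rho_j$ distinct and irreducible. Choosing $\mathfrak h_i$ means *marking* the eigenspaces of $g_i$ that it annihilates. The conditions become the following.

- **(R)** says that $\sum_i\big(N^2-\sum_W(\dim W)^2\big)=2\big(N^2-\sum_jn_j^2\big)$, where $W$ runs over the eigenspaces of $g_i$.
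- **(T)** says that there is exactly one marked eigenspace for each $j$, and that it has the form $(\text{a line in }\rho_j)\otimes\mathbb C^{n_j}$.
- **Balanced** means that the eigenvalues of $g_i$ are the midpoints of consecutive arcs of the unit circle, of lengths $2\pi\dim W/N$.

To check the last statement, let the eigenvalues be $e^{2\pi i\beta_a}$, in cyclic order, with multiplicities $m_a$. Being balanced means that all the numbers
$$f_a=\sum_{b\ne a}m_b\big(\{\beta_a-\beta_b\}-\tfrac12\big)$$
vanish, where braces denote fractional parts. The statement follows from $\sum m_af_a=0$ and
$$f_{a+1}-f_a=N\{\beta_{a+1}-\beta_a\}-\tfrac12(m_a+m_{a+1}).$$

For an irreducible tuple, (R) is Katz's rigidity condition, and the tuple is determined by its spectra [Katz]. Whether unitary matrices with given spectra and product 1 exist is decided by the inequalities of [AW].

Thus every irreducible rigid unitary local system of rank $N$, with local monodromies of finite order, gives an integrable Lie pencil on $\mathfrak{sl}_N$. If some local monodromy has a simple eigenvalue, it also gives an integrable linear deformation of matrix multiplication.

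Finally, suppose that the tuple is irreducible, that one $g_i$ has multiplicities $(1,N-1)$, and that each of the others has $p_i$ equal multiplicities. Then (R) becomes
$$\sum_i\Big(1-\frac1{p_i}\Big)=2-\frac2N .$$
This is the equation for the finite rotation groups of order $N$. The cyclic, dihedral and exceptional orders $12,24,60$ are exactly the matrix sizes of the $\tilde A,\tilde D,\tilde E$ families in [OS3]. We record only this numerical agreement and do not prove an identification with those families.
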